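\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\oti}{\otimes}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
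\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\title[Lifting kernels of amenable groups]
{Lifting kernels of amenable locally compact groups on factors of type II$_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L40; Secondary 46L10, 46L55}

\begin{document}

\begin{abstract}
We prove that every strictly outer cocycle action of an amenable locally
compact group of noncompact dimension at most two on a factor of type II$_1$
can be perturbed to an action. This covers all totally disconnected amenable
groups. We also construct a faithful kernel of a compact group on the AFD
factor of type II$_1$ which has trivial obstruction and does not lift to an
action. The proofs use a recurrence argument, approximately semicircular
elements, and an ergodic action of an iterated wreath product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

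The subject of this paper is the lifting problem for kernels of amenable
locally compact groups on factors of type II$_1$. A $G$-kernel on a factor $N$
is a homomorphism $G\to\Out(N)$ which comes from a Borel map $G\to\Aut(N)$.
The problem asks whether it comes from an action when its obstruction in
$H^3(G,\mathbb T)$ vanishes. We show that the answer is negative in general,
even for a faithful kernel of a compact group on the approximately finite
dimensional (AFD) factor $R$ (Theorem \ref{thm:counter}). We then show that
the answer is positive, on every factor of type II$_1$, for strictly outer
cocycle actions of amenable groups of noncompact dimension at most two
(Theorem \ref{thm:main}). The latter class contains all compact groups, all
totally disconnected amenable groups, $\R^2$, the $ax+b$ group and the motion
group of the plane.

On properly infinite factors the problem was solved for all locally compact
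groups by Sutherland \cite{Su}. On finite factors the discrete amenable case
is well understood. Jones and Sutherland treated finite groups
\cite{Jo}, \cite{Su}, and Ocneanu treated countable amenable groups acting on
$R$ \cite{Oc}. Popa proved that a free cocycle action of a countable amenable
group on any factor of type II$_1$ can be perturbed to an action \cite{Po2}.
Counterexamples for nonamenable groups are found in \cite{CJ}, \cite{Po1} and
\cite{Po2}.

Much less is known for continuous groups. For them the problem is stated as
the second question in the introduction of Nishihara's paper \cite{Ni1}.
Vanishing of 2-cohomology was obtained under the Rohlin property by Masuda and
Tomatsu for $\R$ \cite{MT2} and by Shimada for abelian groups \cite{Sh}.
Nishihara obtained it for strictly outer cocycle actions of compact groups on
$R$ \cite[Theorem D]{Ni1}; see also \cite{Ni2} for the classification of
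actions of groups with a compact open subgroup. The factors in these vanishing
theorems have nontrivial central sequences. Theorem \ref{thm:main} makes no
assumption on the factor, and it contains the theorems of Popa and Nishihara
just quoted. For compact groups we also determine exactly which factors carry
a counterexample: $R$ is the only one. We do not settle the strictly outer
case in noncompact dimension three or more.

Let us describe the proofs. The counterexample is an amplification of an
action, a device which Popa applied to Bernoulli shifts in \cite{Po1}. We
amplify an action of a profinite group which is both outer and ergodic. The
obstruction to lifting is then an integrality property of equivariant modules.

The positive result follows a two step plan used by Ocneanu \cite{Oc} and by
Masuda and Tomatsu \cite[\S4, \S6]{MT1}. One first makes the 2-cocycle small,
and then uses approximate vanishing of 1-cohomology to make successive
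perturbations converge. We carry out both steps in a factor of type
II$_\infty$. There they say that almost invariant projections of trace one
exist, and that any two of them are joined by an almost invariant partial
isometry. The second statement is an analogue of the Connes--St{\o}rmer
transitivity theorem \cite{CS}. For actions of abelian groups such an analogue
is due to Houdayer and Marrakchi \cite{HM}.

In place of Rohlin towers we use an averaging theorem. Its first half is a
weak Dixmier property, which we prove by the recurrence argument that Zhou
introduced for continuous cores \cite{Zh}. Its second half controls the
behavior of the averaging operators under the group. This is related to
Haagerup's work on the bicentralizer \cite{Ha} and to the bicentralizer theory
of actions in \cite{HM}. A further difficulty is absent for discrete groups.
A small projection may move so fast that its translates by a neighborhood of
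the identity span a large projection. We obtain small projections that move
slowly from the edge of the spectrum of an approximately semicircular element.

\section{Preliminaries}

\subsection{Notations}
Locally compact groups are second countable and carry a left Haar measure.
Von Neumann algebras other than ultraproducts have separable preduals. We
write $\Tr$ for a given semifinite trace and also for its tensor product with
the usual trace of a type I factor. The associated norms are $\|\cdot\|_1$ and
$\|\cdot\|_2$. For $b\geq0$, the spectral projection of $b$ for $(t,\infty)$
is denoted by $E_t(b)$.

For positive integrable $b$ and $c$, the inequalities of Powers--St{\o}rmer
and Connes \cite{PS}, \cite[\S1.2]{Co} read
\begin{gather}
\|b^{1/2}-c^{1/2}\|_2^2\leq\|b-c\|_1,\label{eq:PS}\\
\int_0^\infty\|E_t(b)-E_t(c)\|_2^2\,dt
\leq\|b^{1/2}-c^{1/2}\|_2\,\|b^{1/2}+c^{1/2}\|_2.\label{eq:Connes}
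\end{gather}
Let $(a_i)$ be a finite family of self-adjoint elements such that
$\sum_ia_i^2$ is a finite projection $p$. Its \emph{Gaussian sum} is the
random element $X=\sum_i\ga_ia_i$, where the $\ga_i$ are independent standard
real Gaussian variables. The noncommutative Khintchine inequality \cite{LP}
gives universal constants $C_n$ with
\begin{equation}\label{eq:Kh}
\E\Tr(X^{2n})\leq C_n\Tr(p).
\end{equation}

\subsection{Cocycle actions and their stabilizations}
Let $N$ be a factor of type II$_1$. A \emph{cocycle action} of $G$ on $N$ is a
pair of Borel maps $\al\colon G\to\Aut(N)$ and $u\colon G\times G\to U(N)$
with $u_{g,1}=u_{1,g}=1$ and
\[
\al_g\al_h=\Ad u_{g,h}\circ\al_{gh},\qquad
u_{g,h}u_{gh,k}=\al_g(u_{h,k})u_{g,hk}.
\]
We call $u$ a \emph{coboundary} if $w_g\al_g(w_h)u_{g,h}w_{gh}^*=1$ for a
Borel map $w\colon G\to U(N)$. We call $(\al,u)$ \emph{strictly outer} if
$N'\cap(N\rtimes_{\al,u}G)=\C$. A kernel has trivial obstruction exactly when
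it is induced by a cocycle action. It is \emph{faithful} if it is injective,
and it \emph{lifts} if it is induced by a continuous action. Borel
homomorphisms between Polish groups are continuous, so the kernel of $(\al,u)$
lifts whenever $u$ is a coboundary.

Set $M=N\oti B(L^2(G))\oti B(\ell^2)$ and $\tilde\al=\al\oti\id\oti\id$.
Define unitaries $v_g\in N\oti B(L^2(G))\subset M$ by
$(v_g\eta)(s)=u_{g,g^{-1}s}^*\eta(g^{-1}s)$. The cocycle identity gives
\[
v_g\tilde\al_g(v_h)u_{g,h}=v_{gh}.
\]
Hence $\be_g=\Ad v_g\circ\tilde\al_g$ is a continuous action on $M$ which
preserves the trace $\Tr$ induced by the tracial state of $N$. We call
$(M,\be)$ the \emph{stabilization} of $(\al,u)$ (cf.\ \cite{Su}). The
inclusion $M\subset M\rtimes_\be G$ is an amplification of
$N\subset N\rtimes_{\al,u}G$, so $\be$ is strictly outer if $(\al,u)$ is. We
fix isometries $S_1,S_2,\dots\in B(\ell^2)\subset M^\be$ with orthogonal
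ranges.

\begin{lem}\label{lem:partial}
Let $f\in M$ be a projection of trace one. Suppose that a Borel map
$c\colon G\to M$ satisfies
\begin{equation}\label{eq:partial}
c_gc_g^*=f,\qquad c_g^*c_g=\be_g(f),\qquad c_g\be_g(c_h)=c_{gh}.
\end{equation}
Then $u$ is a coboundary.
\end{lem}

\begin{proof}
Let $e$ be a minimal projection of $B(L^2(G))\oti B(\ell^2)$, and identify
$eMe$ with $N$. Take $x\in M$ with $xx^*=e$ and $x^*x=f$. Replacing $c_g$ by
$xc_g\be_g(x^*)$, we may assume $f=e$. Since $v_g^*\be_g(e)v_g=e$, the element
$w_g=c_gv_g$ is a unitary of $eMe$, and
\[
w_g\al_g(w_h)u_{g,h}
=c_g\be_g(c_h)\,v_g\tilde\al_g(v_h)u_{g,h}=w_{gh}.\qedhere
\]
\end{proof}

Fix a probability measure $\mu$ on $G$ with a continuous strictly positive
density. We measure the invariance of $x\in L^2(M)$ by the seminorm
\[
D(x)=\Big(\int_G\|\be_g(x)-x\|_2^2\,d\mu(g)\Big)^{1/2}.
\]
We have $D(x^*)=D(x)\leq2\|x\|_2$ and $D(xy)\leq\|x\|D(y)+D(x)\|y\|$. For each
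compact set $L\subset G$ there is a constant $C_L$ with
\begin{equation}\label{eq:unif}
\sup_{g\in L}\|\be_g(x)-x\|_2\leq C_LD(x).
\end{equation}
To see this, integrate
$\|\be_g(x)-x\|_2\leq\|\be_h(x)-x\|_2+\|\be_{gh}(x)-x\|_2$ over $h$ in a
compact neighborhood of the identity.

\subsection{Noncompact dimension}\label{sub:dim}

\begin{defn}
We say that $G$ has \emph{noncompact dimension at most $d$} if there are an
open subgroup $H$ and compact subgroups $K_0\subset K\subset H$ such that
$K_0$ is normal in $H$, the quotient $H/K_0$ is a Lie group, and
$\dim H/K\leq d$.
\end{defn}

A group with a compact open subgroup has noncompact dimension zero. In the
situation of the definition we put $\Omega=G/K$. It is a disjoint union of
translates of the manifold $H/K$, and it carries a smooth $G$-invariant
measure.

Call a self-adjoint $a\in M^K\cap L^2(M)$ \emph{smooth} if
$s\mapsto\be_s(a)$ is a smooth map $\Omega\to L^2(M)$. Smooth elements
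generate $M^K$. Indeed, $\Tr$ is semifinite on $M^K$, because averaging over
$K$ is a normal trace preserving expectation. If $b\in M^K\cap L^2(M)$ is
self-adjoint and $f\in C_c^\infty(H/K_0)$ is a $K$-biinvariant probability
density, then $\int_Hf(g)\be_g(b)\,dg$ is smooth. It tends to $b$ as the
support of $f$ shrinks to $K$, and it is positive if $b$ is.

\subsection{A relative commutant}
Set $\cA=M\oti B(L^2(\Omega))$. For $x\in M^K$, let
$\pi(x)\in M\oti L^\infty(\Omega)\subset\cA$ be the function
$s\mapsto\be_s(x)$. For $K=\{1\}$ the next lemma is a known form of strict
outerness (see \cite{Va}).

\begin{lem}\label{lem:comm}
If $\be$ is strictly outer, then $\pi(M^K)'\cap\cA=L^\infty(\Omega)$.
\end{lem}

\begin{proof}
Put $\tilde\cA=M\oti B(L^2(G))$ and define $\pi\colon M\to\tilde\cA$ by the
same formula. Let $\lambda$ and $\rho$ be the left and right regular
representations. The crossed product $\pi(M)\vee\rho(G)$ is the fixed point
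algebra of $\theta=\be\oti\Ad\lambda$ \cite[\S X.1]{Ta}. A von Neumann algebra
with a $G$-action which contains an equivariant unital copy of $L^\infty(G)$
is generated by this copy and the fixed points \cite[\S II.2]{NT}. Applying
this to $\pi(M)'\cap\tilde\cA$ and $\theta$, we get
$\pi(M)'\cap\tilde\cA=L^\infty(G)$.

Hence $B=\pi(M)\vee\rho(K)$ satisfies $B'\cap\tilde\cA=L^\infty(\Omega)$. For
the projection $q=\int_K\rho_k\,dk\in B$ we have $q\tilde\cA q=\cA$ and
$qBq=\pi(M^K)q$. It remains to use the identity
$(qBq)'\cap q\tilde\cA q=(B'\cap\tilde\cA)q$.
\end{proof}

\section{Kernels of compact groups}

For a compact group, the stabilization has many invariant finite projections.
The only question is whether the trace of one of them can be prescribed. No
strict outerness is assumed in this section.

\subsection{Factors which are not AFD}

\begin{prop}\label{prop:compact}
Let $(\al,u)$ be a cocycle action of a compact group on a factor $N$ of type
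II$_1$. If $N$ is not AFD, then $u$ is a coboundary.
\end{prop}

\begin{proof}
The trace is semifinite on $M^\be$. If $q$ is a minimal projection of $M^\be$,
then the group acts ergodically on $qMq$. A von Neumann algebra with an
ergodic action of a compact group is injective \cite{HLS}. So $N$ would be
injective, and hence AFD \cite{Co}. Thus $M^\be$ has no minimal projection,
and it contains a projection $f$ of trace one. Apply Lemma \ref{lem:partial}
with $c_g=f$.
\end{proof}

\subsection{An outer ergodic action}
We define finite 2-groups $G_n$ and matrix algebras $A_n$ inductively. Put
$G_0=\{1\}$ and
\[
A_n=\bigotimes_{G_{n-1}}M_2(\C),\qquad
V_n=(\Z_2\times\Z_2)^{G_{n-1}},\qquad G_n=V_n\rtimes G_{n-1}.
\]
The wreath product $G_n$ acts on $A_n$: the group $V_n$ conjugates by Pauli
matrices in each tensor factor, and $G_{n-1}$ permutes the factors by left
translation. The action of $V_n$ on $A_n$ is ergodic, and $|V_n|=\dim A_n$.

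Let $G=\varprojlim G_n$, and let $G^{(n)}$ be the kernel of $G\to G_n$. Let
$\ga$ be the product action of $G$ on $R=\bigotimes_{n\geq1}A_n$. Set
$R_n=\bigotimes_{m>n}A_m$ and $B_{n,m}=A_{n+1}\oti\dots\oti A_m$. Then
\begin{equation}\label{eq:order}
[G^{(n)}:G^{(m)}]=\dim B_{n,m},\qquad [R:R_n]=|G_n|.
\end{equation}

\begin{lem}\label{lem:erg}
The group $G^{(n)}$ acts ergodically on $R_n$ for every $n\geq0$, and $\ga_g$
is outer for every $g\neq1$.
\end{lem}

\begin{proof}
For $m>n$, the subgroup $G^{(m-1)}$ acts trivially on $B_{n,m-1}$ and through
$V_m$ on $A_m$. So its fixed point algebra in $B_{n,m}$ is $B_{n,m-1}$. By
induction $G^{(n)}$ is ergodic on $B_{n,m}$. The expectations
$R_n\to B_{n,m}$ are equivariant, and the first assertion follows.

Let $z_n\in A_n$ be a Pauli matrix in the tensor factor at $1\in G_{n-1}$. The
sequence $(z_n)$ is central. If $g\neq1$, then $\ga_g(z_n)$ lies in another
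tensor factor for large $n$, so $\|\ga_g(z_n)-z_n\|_2=\sqrt2$.
\end{proof}

By \eqref{eq:order}, these ergodic actions have full multiplicity in the sense
of Wassermann \cite{Wa}. We need the following consequence.

\begin{lem}\label{lem:integer}
Let $\cH$ be a right $R_n$-module with a continuous unitary representation $T$
of $G^{(n)}$ such that $T_g(\eta x)=T_g(\eta)\ga_g(x)$. Then $\dim_{R_n}\cH$
is an integer or infinite.
\end{lem}

\begin{proof}
For $m\geq n$, let $\cH_m$ be the space of $G^{(m)}$-fixed vectors. It is a
module over $B_{n,m}^{\mathrm{op}}\rtimes(G^{(n)}/G^{(m)})$. This algebra acts
irreducibly on $L^2(B_{n,m})$ by ergodicity, and it has dimension
$(\dim B_{n,m})^2$ by \eqref{eq:order}. So it is a full matrix algebra, and
$\cH_m$ is a multiple of $L^2(B_{n,m})$. In particular $\cH_m$ is spanned by
$\cH_nB_{n,m}$. The union of the $\cH_m$ is dense, so $\cH_nR_n$ is total in
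$\cH$.

For $\eta,\eta'\in\cH_n$, the normal functional
$x\mapsto\langle\eta x,\eta'\rangle$ on $R_n$ is invariant. It is therefore
$\langle\eta,\eta'\rangle$ times the tracial state. This shows
$\cH\cong\cH_n\oti L^2(R_n)$.
\end{proof}

\subsection{Amplifications}
In this subsection we put $M=R\oti B(\ell^2)$ and $\be=\ga\oti\id$. Let
$p\in M$ be a projection of trace $t\in(0,\infty)$. Choose a Borel family of
partial isometries $x_g\in M$ with $x_gx_g^*=p$, $x_g^*x_g=\be_g(p)$ and
$x_1=p$. Then
\[
\al_g=\Ad x_g\circ\be_g,\qquad u_{g,h}=x_g\be_g(x_h)x_{gh}^*
\]
is a cocycle action on $pMp\cong R$. Up to conjugacy its kernel $\kappa^t$
depends only on $t$. This kernel has trivial obstruction, and it is faithful
by Lemma \ref{lem:erg}.

\begin{thm}\label{thm:counter}
The kernel $\kappa^t$ lifts if and only if $t$ is a dyadic rational. In
particular, $\kappa^{1/3}$ is a faithful kernel of a compact group on $R$
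which has trivial obstruction and does not lift.
\end{thm}

\begin{proof}
If $t$ is dyadic, we can take $p$ in $B_{0,n}\oti B(\ell^2)$ for some $n$.
The action which is trivial on $B_{0,n}\oti B(\ell^2)$ and equal to $\ga$ on
$R_n$ fixes $p$, and it agrees with $\be$ modulo inner automorphisms. Its
restriction to $pMp$ lifts $\kappa^t$.

Conversely, suppose that $\Ad w_g\circ\al_g$ is a continuous action for some
$w_g\in U(pMp)$. The map $U(pMp)/\mathbb T\to\Aut(pMp)$ is continuous and
injective, so $w$ can be chosen Borel. Put $y_g=w_gx_g$. Then $y_g\be_g(y_h)$
is a scalar multiple of $y_{gh}$. Let $e$ be a minimal projection of
$B(\ell^2)$. The right $R$-module $\cH=pL^2(M)e$ has dimension $t$, and
$T_g\eta=y_g\be_g(\eta)$ defines a projective representation on $\cH$ with
$T_g(\eta x)=T_g(\eta)\ga_g(x)$.

The induced homomorphism $G\to PU(\cH)$ is Borel, and hence continuous. The
average over $G$ of a rank one projection is a nonzero compact positive
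operator commuting with $T$. So there is a nonzero finite dimensional
invariant subspace $\cH'$. The Lie group $PU(\cH')$ has no small subgroups,
so some $G^{(n)}$ acts on $\cH'$ by scalars. Dividing $T_g$ by these scalars,
we obtain a unitary representation of $G^{(n)}$ on $\cH$, which is Borel and
hence continuous. By Lemma \ref{lem:integer} and \eqref{eq:order},
$t|G_n|=\dim_{R_n}\cH$ is an integer. Since $|G_n|$ is a power of $2$, the
number $t$ is dyadic.
\end{proof}

\section{Averaging theorem}

In this section and the next two, $G$ is an amenable group of noncompact
dimension at most two, and $(M,\be)$ is the stabilization of a strictly outer
cocycle action of $G$. We use $K$, $\Omega$, $\cA$ and $\pi$ as in \S2.

\subsection{Recurrence}
The cutoffs in the following lemma are of the kind used by Voiculescu for
Hilbert--Schmidt perturbations of normal operators \cite{Vo}.

\begin{lem}\label{lem:cutoff}
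Let $a_1,\dots,a_k$ be smooth and put $U_j=\pi(e^{ia_j})$. There are positive
contractions $\chi_n\in\cA\cap L^2(\cA)$ such that $\chi_n\to1$ strongly and
$\|[U_j,\chi_n]\|_2\to0$ for each $j$.
\end{lem}

\begin{proof}
Since $\|e^{ia}-e^{ib}\|_2\leq\|a-b\|_2$, the function $F_j=U_j-1$ is a
locally Lipschitz map $\Omega\to L^2(M)$. Let $d=\dim\Omega$. Partition
$\Omega$ into Borel sets $\Omega_l$, each relatively compact in a chart.
Identify $L^2(\Omega_l)$ with a subspace of $L^2(\R^d)$, compatibly with
multiplication operators. On $\Omega_l$, the map $F_j$ agrees with a compactly
supported Lipschitz map $F\colon\R^d\to L^2(M)$. Such a map satisfies
$\int\|F(t+r)-F(t)\|_2^2\,dt\leq C|r|^2$.

Take $\psi\in C_c^\infty(\R^d)$ with $0\leq\psi\leq1$. Compress the Fourier
multiplier with symbol $\psi$ to $L^2(\Omega_l)$. We get a positive
Hilbert--Schmidt contraction with kernel $\check\psi(s-t)$, and
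\[
\iint\|F(s)-F(t)\|_2^2\,|\check\psi(s-t)|^2\,ds\,dt
\leq C\int|r|^2|\check\psi(r)|^2\,dr=C'\int|\nabla\psi|^2.
\]
For $d=1,2$ we can let $\psi\to1$ pointwise with $\int|\nabla\psi|^2\to0$, by
using logarithmic cutoffs. For $d=0$ each $\Omega_l$ is a point, and we take
the identity operator.

Finite direct sums over $l$ now give positive Hilbert--Schmidt contractions
$\chi'$ on $L^2(\Omega)$, with compactly supported kernels, such that
$\chi'\to1$ strongly and the kernels $(F_j(s)-F_j(t))\chi'(s,t)$ tend to $0$
in $L^2$. For a finite projection $q\in M$, the kernel of $[U_j,q\oti\chi']$
is $(F_j(s)q-qF_j(t))\chi'(s,t)$. As $q$ increases to $1$, it converges in
$L^2$ to the preceding kernel, by dominated convergence. So suitable elements
$q\oti\chi'$ have the required properties.
\end{proof}

Step A of the next proof is Zhou's argument \cite[\S1.4]{Zh} in a tracial
setting.

\begin{prop}\label{prop:dix}
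Let $h_1,\dots,h_r\in L^1(\cA)$ annihilate $L^\infty(\Omega)$, and let
$\vep>0$. There is a convex combination $\Phi$ of maps $\Ad\pi(w)$ with
$w\in U(M^K)$ such that $\|\Phi(h_l)\|_1<\vep$ for all $l$.
\end{prop}

\begin{proof}
Take smooth contractions $a_1,a_2,\dots$ which generate $M^K$, and put
$U_j=\pi(e^{ia_j})$. Fix $k$ and set
\[
\cP=\frac1{2k}\sum_{j=1}^k(\Ad U_j+\Ad U_j^*),\qquad
\cA_k=\{U_1,\dots,U_k\}'\cap\cA.
\]
The form $\cE(y,z)=\Tr(z^*(y-\cP y))$ on $L^2(\cA)$ satisfies
$\cE(y,y)=\frac1{2k}\sum_j\|[U_j,y]\|_2^2$.

\textbf{Step A}. We prove that every fixed point $x\in\cA$ of $\cP$ lies in
$\cA_k$.

We may assume $x=x^*$. Then
\[
b:=\cP(x^2)-x^2
=\frac1{2k}\sum_j\big((U_jxU_j^*-x)^2+(U_j^*xU_j-x)^2\big),
\]
and we must show $b=0$. Let $q\in\cA$ be a finite projection and put
$y=b^{1/2}qb^{1/2}\leq b$. The integrable element $z_n=\sum_{i<n}\cP^i(y)$
satisfies $0\leq z_n\leq\cP^n(x^2)-x^2\leq\|x\|^2$. Hence
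$\cE(z_n,z_n)=\Tr(z_n(y-\cP^ny))\leq\|x\|^2\Tr(y)$. For self-adjoint
$\chi\in L^2(\cA)$, the Cauchy--Schwarz inequality gives
\[
\Tr(\chi(y-\cP^ny))=\cE(z_n,\chi)
\leq\|x\|\Tr(y)^{1/2}\cE(\chi,\chi)^{1/2}.
\]
As $(z_n)$ is increasing and bounded, $\cP^ny\to0$ $\sigma$-weakly. This
sequence is bounded in $L^2(\cA)$, so it also tends to $0$ weakly there. Thus
$\Tr(\chi y)\leq\|x\|\Tr(y)^{1/2}\cE(\chi,\chi)^{1/2}$. Lemma
\ref{lem:cutoff} now yields $\Tr(y)=0$. Since $q$ is arbitrary, $b=0$.

\textbf{Step B}. We pass to the predual.

Put $\Phi_n=\frac1n\sum_{i<n}\cP^i$. For contractions $x_n\in\cA$, every
$\sigma$-weak cluster point of $\Phi_n(x_n)$ is fixed by $\cP$. Since
$\Tr(x_n\Phi_n(h_l))=\Tr(\Phi_n(x_n)h_l)$, Step A shows that
$\limsup_n\|\Phi_n(h_l)\|_1$ is at most the norm of $h_l$ as a functional on
$\cA_k$. By Lemma \ref{lem:comm}, $\cA_k$ decreases to $L^\infty(\Omega)$. By
compactness of the unit ball, this norm tends to $0$ as $k\to\infty$.
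\end{proof}

\subsection{Equivariant averaging}
The unitaries in Proposition \ref{prop:dix} may move arbitrarily fast under
$\be$. We replace them by the entries of the square root of an averaged Gram
matrix. The same square root appears in the ``pretty good measurement'' of
quantum information theory \cite{HW}. For a projection $p$ we write
$p_g=\be_g(p)$.

\begin{thm}\label{thm:avg}
Let $p\in M$ be a nonzero finite projection, $L\subset G$ a compact set,
$\cF\subset M$ a strongly compact set of contractions, and $\vep>0$. There is
a finite family of self-adjoint elements $a_i\in pMp$ with $\sum_ia_i^2=p$
such that, for all $g,h\in L$ and $A,B\in\cF$,
\begin{enumerate}
\item
$\displaystyle\Big|\sum_i\Tr(\be_g(a_i)A\be_h(a_i)B)
-\frac{\Tr(p_gAp_h)\Tr(p_hBp_g)}{\Tr(p)}\Big|<\vep$,
\item
$\displaystyle\sum_i|\Tr(\be_g(a_i)A)|^2<\vep$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $1\in L$ and $1\in\cF$. Let $\de>0$. Below, $\approx$ means
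equality up to an error which tends to $0$ with $\de$, uniformly in $g,h,A,B$.

\textbf{Step A}. We construct the family.

By amenability there is a unit vector $\xi\in L^2(\Omega)$ such that
$\nu=|\xi|^2$ satisfies $\|g\nu-\nu\|_1<\de$ for $g\in L$. Let $\omega_\xi$ be
the projection onto $\C\xi$. The set
$\mathcal Z=\{p_gAp_h\mid g,h\in L,\ A\in\cF\}$ is compact in $L^1(M)$. Put
$\bar p=p/\Tr(p)$. Apply Proposition \ref{prop:dix} to the elements
$(z-\Tr(z)\bar p)\oti\omega_\xi$, with $z$ in a sufficiently fine finite net
of $\mathcal Z$. Let $\Phi=\sum_{j=1}^mt_j\Ad\pi(w_j)$ be the resulting map.
Define $W\in M\oti B(\C^m,L^2(\Omega))$ by
\[
W(\eta\oti\de_j)=t_j^{1/2}\pi(w_j)(\eta\oti\xi),\qquad\eta\in L^2(M).
\]
We identify $z\in M$ with $z\oti1\in M\oti M_m(\C)$. Then
$WzW^*=\Phi(z\oti\omega_\xi)$. So, with $d=W\bar pW^*$, we can arrange
\begin{equation}\label{eq:merge}
\|WzW^*-\Tr(z)d\|_1<\de\qquad\text{for all }z\in\mathcal Z.
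\end{equation}
Moreover $W^*W=\int_\Omega\be_s(Z)\nu(s)\,ds$, where
$Z=((t_it_j)^{1/2}w_i^*w_j)_{i,j}$ is positive and its diagonal entries sum to
$1$. Put $\Gamma_g=p_gW^*Wp_g$. Since $\|p_g\be_s(Z)p_g\|_1=\Tr(p)$, the
inequality \eqref{eq:PS} gives
\begin{equation}\label{eq:gram}
\|\be_g(\Gamma_1^{1/2})-\Gamma_g^{1/2}\|_2^2
\leq\|\be_g(\Gamma_1)-\Gamma_g\|_1\leq\de\Tr(p)\qquad(g\in L).
\end{equation}
Expand $\Gamma_1^{1/2}=\sum_ia_i\oti b_i$ in a self-adjoint orthonormal basis
$(b_i)$ of $(M_m(\C),\Tr)$. The $a_i$ are self-adjoint elements of $pMp$, and
$\sum_ia_i^2=(\id\oti\Tr)(\Gamma_1)=p$.

\textbf{Step B}. We verify (1) for small $\de$.

Put $d_g=Wp_gW^*$. Take the polar decomposition
$Wp_g=V_g\Gamma_g^{1/2}=d_g^{1/2}V_g$, and let $T$ be the contraction
$V_gAV_h^*$. Note that $\Gamma_g^{1/2}=V_g^*Wp_g=p_gW^*V_g$. By
\eqref{eq:gram} and \eqref{eq:merge},
\begin{align*}
\sum_i\Tr(\be_g(a_i)A\be_h(a_i)B)
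&\approx\Tr(\Gamma_g^{1/2}A\Gamma_h^{1/2}B)\\
&=\Tr(T\,Wp_hBp_gW^*)\approx\Tr(p_hBp_g)\Tr(Td).
\end{align*}
By \eqref{eq:merge} and \eqref{eq:PS}, we have
$\|d_g^{1/2}-\Tr(p)^{1/2}d^{1/2}\|_2^2<\de$ for $g\in L$. Therefore
\[
\Tr(p)\Tr(Td)\approx\Tr(d_g^{1/2}Td_h^{1/2})
=\Tr(Wp_gAp_hW^*)=\Tr(p_gAp_h).
\]

\textbf{Step C}. We deduce (2) from (1), applied to a larger $\cF$ and a
smaller $\vep$.

The seminorm $y\mapsto(\sum_i|\Tr(a_iy)|^2)^{1/2}$ is dominated by
$\|p\|_2\|y\|_2$. We need it to be small on the $\|\cdot\|_2$-compact set of
all $p\be_g^{-1}(A)p$. So it suffices to make it small on finitely many given
unitaries $y\in pMp$. Divide $p$ into projections $q_1,\dots,q_n$ of equal
trace. Since $\Tr(a_iy)=\sum_l\Tr(q_lya_iq_l)$, we get
\[
\sum_i|\Tr(a_iy)|^2\leq\Tr(p)\sum_{i,l}\|q_lya_iq_l\|_2^2
=\Tr(p)\sum_{l}\sum_i\Tr(a_i\,y^*q_ly\,a_i\,q_l).
\]
Add the elements $q_l$ and $y^*q_ly$ to $\cF$. By (1), the right hand side can
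be made arbitrarily close to $\Tr(p)^2/n$, and $n$ is at our disposal.
\end{proof}

\section{Cohomology vanishing I}

The aim of this section is to find almost invariant projections of trace one.
This is the approximate form of 2-cohomology vanishing. Amenability alone
gives almost invariant finite projections, but with no bound on their traces.

\subsection{Approximately semicircular elements}
Let $\sigma$ be the semicircle law on $[-2,2]$. In the variable
$x=2\cos\theta$ we have $d\sigma=\frac2\pi\sin^2\theta\,d\theta$, and the
orthonormal polynomials are $P_j(x)=\sin((j+1)\theta)/\sin\theta$. Polynomials
in an element of $pMp$ are computed with unit $p$. The next lemma is a central
limit theorem. Its limit is an operator-valued semicircular system in the
sense of \cite{Shl}.

\begin{lem}\label{lem:semi}
Let $p\in M$ be a nonzero finite projection, and put
$\varphi(g)=\Tr(pp_g)/\Tr(p)$. Let $m$ be a compactly supported probability
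measure on $G$. There are self-adjoint elements $x_n\in pMp$ such that, for
all $j,l\geq0$,
\[
\Tr\big(P_j(x_n)\be_g(P_l(x_n))\big)\longrightarrow
\de_{j,l}\Tr(p)\varphi(g)^{j+1}\qquad\text{in }L^2(G,m).
\]
\end{lem}

\begin{proof}
Put $L=\supp m\cup\{1\}$ and fix $n$. By Theorem \ref{thm:avg}, choose
families $(a_i^r)_i$ successively for $r=1,\dots,n$. At stage $r$, let $\cF$
be the set of words of length at most $n$ in the elements $p_h$ and
$\be_h(a_i^{r'})$, where $h\in L$ and $r'<r$. Take
$\vep=n^{-1}(N_r+1)^{-n}$, where $N_r$ is the total size of the earlier
families. Let $Y_r$ be independent Gaussian sums of these families, and set
$X_n=n^{-1/2}\sum_rY_r$. For fixed $a,b\geq0$ we study the real random
variable
\[
\Theta_n(g)=\Tr(pX_n^a\,p_g\be_g(X_n)^b).
\]
All limits below are uniform in $g\in L$.

\textbf{Step A}. We reduce $\E\Theta_n(g)$ to a sum over pairings.

Expand in the labels $r$ of the $a+b$ letters. By H\"older's inequality and
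\eqref{eq:Kh}, each term is $O(n^{-(a+b)/2})$. A term vanishes if some label
occurs only once. Among the other terms, those in which some label occurs at
least three times contribute $O(n^{-1/2})$ in total. In the remaining terms
the labels define a pairing of the letters. Taking the expectation replaces
the two letters with label $r$ by $a_i^r$ or $\be_g(a_i^r)$, with a common
index $i$ which is summed over.

\textbf{Step B}. We evaluate the term of a pairing.

Consider more generally a product of traces of such paired words, and let $r$
be the largest label in it. Suppose that the two letters with label $r$ lie in
the same trace. By Theorem \ref{thm:avg}~(1), summing over their index cuts
this trace into two traces and produces a factor $1/\Tr(p)$. Suppose instead
that they lie in different traces. Then the sum over their index is
$O(\vep)$, by Theorem \ref{thm:avg}~(2) and the Cauchy--Schwarz inequality.
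In both cases the choice of $\vep$ makes the error $O(1/n)$ after summation
over the other indices.

Remove the labels in decreasing order. If two pairs cross, then cutting along
the first separates the two letters of the second, so the term is $O(1/n)$. A
noncrossing pairing, drawn in a disc, has $(a+b)/2+1$ regions, and each region
leaves one trace. This trace is $\Tr(pp_g)$ if the region meets both of the
arcs $pX_n^a$ and $p_g\be_g(X_n)^b$, and it is $\Tr(p)$ otherwise. If $j$
pairs join the two arcs, then $j+1$ regions meet both. So the value of the
pairing is $\Tr(p)\varphi(g)^{j+1}+O(1/n)$.

\textbf{Step C}. We conclude.

Let $N(a,j)$ be the number of noncrossing partial pairings of $a$ points on a
line with $j$ unpaired points, none of them enclosed by a pair. Steps A and B
give
\begin{equation}\label{eq:moment}
\E\Theta_n(g)\longrightarrow\Tr(p)\sum_jN(a,j)N(b,j)\varphi(g)^{j+1}.
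\end{equation}
The same steps apply to $\E\Theta_n(g)^2$. There the pairings which link the
two traces are negligible, so the variance of $\Theta_n(g)$ tends to $0$. By a
diagonal argument over $(a,b)$, we can choose values $x_n$ of $X_n$ for which
$\Theta_n$ converges in $L^2(G,m)$ to the limit in \eqref{eq:moment}, for all
$a$ and $b$. Finally, the recursion $xP_j=P_{j+1}+P_{j-1}$ gives
$x^a=\sum_jN(a,j)P_j(x)$. This triangular change of basis turns
\eqref{eq:moment} into the stated formula.
\end{proof}

\subsection{Small almost invariant projections}
A polynomial of degree $k$ can concentrate on a spectral interval of measure
about $k^{-3}$. We will see that about $k^2$ translates of it suffice to
approximate its orbit over a given compact set.

\begin{prop}\label{prop:small}
For every $\vep>0$ there is a nonzero projection $f\in M$ with $\Tr(f)<\vep$
and $D(f)^2\leq\vep\Tr(f)$.
\end{prop}

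\begin{proof}
Fix a nonzero positive smooth element $a$ and numbers
$0<t_0<t_1<\|a\|^2$. For $t\in[t_0,t_1]$, the trace of $E_t(a^2)$ lies between
two positive constants. Below, $C$ denotes constants which depend only on
these choices, and $C_\de$ denotes constants which may also depend on $\de$
and $\nu$. Let $\de>0$. By amenability there is a compactly supported
probability density $\nu$ on $G$ with
\[
\int_G\|g\nu-\nu\|_1\,d\mu(g)<\de.
\]
Let $k>1/\de$ be an integer.

\textbf{Step A}. We choose a base projection.

The map $s\mapsto\be_s(a)$ factors through a smooth map on $\Omega$, and
$\dim\Omega\leq2$. So there is a Borel map $s\mapsto s'$ from $\supp\nu$ into
a subset $J\subset\supp\nu$ with $|J|\leq C_\de k^2$ such that
$\|\be_s(a)-\be_{s'}(a)\|_2\leq\de/k$. By \eqref{eq:Connes}, some
$p=E_t(a^2)$ with $t\in[t_0,t_1]$ satisfies
$\int\|p_s-p_{s'}\|_2^2\,\nu(s)\,ds\leq C\de/k$. With $\varphi$ as in Lemma
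\ref{lem:semi}, this means
\begin{equation}\label{eq:phi}
\int k\big(1-\varphi(s'^{-1}s)\big)\nu(s)\,ds\leq C\de.
\end{equation}

\textbf{Step B}. We find a concentrated vector which moves slowly.

Put $P=k^{-1/2}\sum_{j=0}^{k-1}P_j$ and $I=(2\cos(1/(\de k)),\infty)$. Since
$|\sum_{j=1}^k\sin j\theta|\leq\pi/\theta$ on $(0,\pi]$, we have
\[
\sigma(I)\leq(\de k)^{-3},\qquad
\int_{\R\setminus I}P^2\,d\sigma
\leq\frac2{\pi k}\int_{1/(\de k)}^\pi\frac{\pi^2}{\theta^2}\,d\theta
\leq2\pi\de.
\]
Apply Lemma \ref{lem:semi}, where $m$ is the average of the point mass at $1$
and the image of $\nu$ under $s\mapsto s'^{-1}s$. Taking $g=1$ shows that the
spectral distribution of $x_n$ in $pMp$ converges to $\sigma$ in moments. For
$\zeta_n=P(x_n)/\|P(x_n)\|_2$, we also have, in $L^2(G,m)$,
\[
\langle\be_g(\zeta_n),\zeta_n\rangle\longrightarrow
\frac1k\sum_{j=1}^k\varphi(g)^j\geq1-k(1-\varphi(g)).
\]
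Take $n$ large, put $\zeta=\zeta_n$, and let $q$ be the spectral projection of
$x_n$ for $I$. Using \eqref{eq:phi}, we obtain
\begin{gather*}
\Tr(q)\leq C_\de k^{-3},\qquad\|\zeta-q\zeta\|_2^2\leq C\de,\\
\int\|\be_s(\zeta)-\be_{s'}(\zeta)\|_2^2\,\nu(s)\,ds\leq C\de.
\end{gather*}

\textbf{Step C}. We average over $\nu$.

Set $h=\int\be_s(\zeta^2)\nu(s)\,ds$ and $Q=\bigvee_{s\in J}\be_s(q)$. Then
$\Tr(h)=1$, $\Tr(Q)\leq C_\de/k$, and
\[
\Tr((1-Q)h)=\int\|(1-Q)\be_s(\zeta)\|_2^2\,\nu(s)\,ds\leq C\de.
\]
Since $\|\be_g(h)-h\|_1\leq\|g\nu-\nu\|_1$, the inequalities \eqref{eq:PS} and
\eqref{eq:Connes} give $\int_0^\infty D(E_t(h))^2\,dt\leq2\de^{1/2}$. We also
have $\int_0^\infty E_t(h)\,dt=h$. Hence some nonzero $f=E_t(h)$ with $t>0$
satisfies
\[
D(f)^2+\Tr((1-Q)f)\leq(C\de+2\de^{1/2})\Tr(f).
\]
Choose $\de$ so that $C\de+2\de^{1/2}\leq\min(\vep,1/2)$. Then
$D(f)^2\leq\vep\Tr(f)$ and $\Tr(f)\leq2\Tr(Qf)\leq2C_\de/k$. It remains to
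take $k$ large.
\end{proof}

\begin{cor}\label{cor:exist}
For every $\de>0$ there is a projection $e\in M$ with $\Tr(e)=1$ and
$D(e)<\de$.
\end{cor}

\begin{proof}
Take $f$ as in Proposition \ref{prop:small}, and let $n$ be the integer part
of $1/\Tr(f)$. The projection $f'=\sum_{i=1}^nS_ifS_i^*$ satisfies
$1-\vep<\Tr(f')\leq1$ and $D(f')^2=nD(f)^2\leq\vep$. Any projection $e\geq f'$
of trace one has $D(e)\leq3\vep^{1/2}$.
\end{proof}

\section{Cohomology vanishing II}

To pass from approximate solutions to an exact one, we must compare two
approximate solutions. The following transitivity theorem plays the role of
approximate vanishing of 1-cohomology.

\begin{thm}\label{thm:trans}
For every $\vep>0$ there is $\de>0$ with the following property. If
$e,f\in M$ are projections of trace one with $D(e),D(f)<\de$, then there is
$y\in M$ with $yy^*=e$, $y^*y=f$ and $D(y)<\vep$.
\end{thm}

\begin{proof}
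Suppose that the conclusion fails for some $\vep$ and pairs $(e_n,f_n)$ with
$D(e_n),D(f_n)\to0$. Replacing them by $S_1e_nS_1^*$ and $S_2f_nS_2^*$, we may
assume $e_nf_n=0$. Put $p_n=e_n+f_n$. Let $\omega$ be a free ultrafilter, and
let $\cN$ be the tracial ultraproduct of the factors $p_nMp_n$. Set
\[
\cN_0=\{(x_n)\in\cN\mid\lim_{n\to\omega}D(x_n)=0\}.
\]
By the properties of $D$, this is a well defined unital $*$-subalgebra which
is closed for $\|\cdot\|_2$. So it is a von Neumann subalgebra. It contains
$(e_n)$ and $(f_n)$.

We claim that $\cN_0$ is a factor. Otherwise its center contains a nonzero
element $z=(z_n)$ with $\|z_n\|\leq1$ and $\Tr(z_n)=0$. Take compact sets
$L_n\ni1$ with $\mu(L_n)\to1$. Apply Theorem \ref{thm:avg} to $p_n$, $L_n$,
$\{1,z_n,z_n^*\}$ and $1/n$, and let $X_n$ be the Gaussian sum of the
resulting family. For $g\in L_n$ we get
\begin{align*}
\E\|\be_g(X_n)-X_n\|_2^2
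&\leq2\Tr(p_n)-2\frac{\Tr(p_n\be_g(p_n))^2}{\Tr(p_n)}+\frac2n\\
&\leq2\|\be_g(p_n)-p_n\|_2^2+\frac2n.
\end{align*}
Since $\E\|X_n\|_2^2=2$, it follows that $\E D(X_n)^2\to0$. The same theorem
gives
\[
\E\|[X_n,z_n]\|_2^2\geq2\|z_n\|_2^2-2/n.
\]

Let $Y_n$ be obtained from $X_n$ by applying the function
$t\mapsto\max(-r,\min(t,r))$. A 1-Lipschitz function does not increase
$\|\cdot\|_2$-distances between self-adjoint elements, so
$D(Y_n)\leq D(X_n)$. By \eqref{eq:Kh},
\[
\E\|X_n-Y_n\|_2^2\leq r^{-2}\,\E\Tr(X_n^4)\leq2C_2r^{-2}.
\]
So for a large fixed $r$ there is $c>0$ with $\E\|[Y_n,z_n]\|_2^2\geq2c$ for
$\omega$-almost all $n$. These random variables are uniformly bounded. Hence
the probability of $\|[Y_n,z_n]\|_2^2\geq c$ is bounded below for these $n$.
By Markov's inequality we can choose values of $Y_n$ in these events with
$D(Y_n)\to0$. They define an element of $\cN_0$ which does not commute with
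$z$. This proves the claim.

The projections $(e_n)$ and $(f_n)$ have the same trace, so they are joined by
a partial isometry in $\cN_0$. Since $e_n$ and $f_n$ are equivalent in
$p_nMp_n$, this partial isometry has a representing sequence $(y_n)$ with
$y_ny_n^*=e_n$ and $y_n^*y_n=f_n$. Then $D(y_n)\to0$ along $\omega$, which is
a contradiction.
\end{proof}

\section{Main theorem}

\subsection{Amenable groups}
We now join a sequence of increasingly invariant projections by Theorem
\ref{thm:trans}. The projections need not converge, but the associated
coboundaries do.

\begin{thm}\label{thm:main}
Let $G$ be an amenable locally compact group of noncompact dimension at most
two, and let $N$ be a factor of type II$_1$. For every strictly outer cocycle
action $(\al,u)$ of $G$ on $N$, the 2-cocycle $u$ is a coboundary. In
particular, the kernel of $(\al,u)$ lifts.
\end{thm}

\begin{proof}
Choose a decreasing sequence $\de_n\leq2^{-n}$ such that $\de_n$ works in
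Theorem \ref{thm:trans} for $\vep=2^{-n}$. By Corollary \ref{cor:exist}, there
are projections $e_n$ of trace one with $D(e_n)<\de_n$. Take $y_n$ with
\[
y_ny_n^*=e_n,\qquad y_n^*y_n=e_{n+1},\qquad D(y_n)<2^{-n}.
\]
Put $x_1=e_1$ and $x_{n+1}=x_ny_n$, so that $x_nx_n^*=e_1$ and
$x_n^*x_n=e_n$. The contractions $c_g^n=x_n\be_g(x_n^*)$ satisfy
\begin{align*}
\|c_g^{n+1}-c_g^n\|_2&\leq\|y_n\be_g(y_n^*)-e_n\be_g(e_n)\|_2\\
&\leq\|\be_g(y_n)-y_n\|_2+\|\be_g(e_n)-e_n\|_2.
\end{align*}
By \eqref{eq:unif}, they converge in $\|\cdot\|_2$, uniformly on compact sets,
to a continuous map $c\colon G\to M$. We have
\begin{gather*}
c_g^n(c_g^n)^*=x_n\be_g(e_n)x_n^*,\qquad
(c_g^n)^*c_g^n=\be_g(x_n)e_n\be_g(x_n^*),\\
c_g^n\be_g(c_h^n)=x_n\be_g(e_n)\be_{gh}(x_n^*).
\end{gather*}
Since $\|\be_g(e_n)-e_n\|_2\to0$, the limit $c$ satisfies \eqref{eq:partial}
with $f=e_1$. Lemma \ref{lem:partial} completes the proof.
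\end{proof}

\begin{rem}
By Theorem \ref{thm:counter}, strict outerness cannot be weakened to
faithfulness of the kernel. The bound on the dimension is used only in Lemma
\ref{lem:cutoff} and in Step A of Proposition \ref{prop:small}. We do not know
whether Theorem \ref{thm:main} holds for $\R^3$.
\end{rem}

\subsection{Amalgamated free products}
Popa's argument for amalgams over finite groups \cite[Proposition 1.5]{Po2}
now gives nonamenable examples. One of them is $SL_2(\Q_p)$, which is an
amalgam of two compact groups over an open subgroup \cite{Se}.

\begin{cor}
Let $G=G_1*_KG_2$, where $G_1$ and $G_2$ are amenable locally compact groups
and $K$ is a common compact open subgroup. Then the 2-cocycle of every
strictly outer cocycle action of $G$ on a factor of type II$_1$ is a
coboundary.
\end{cor}

\begin{proof}
The restrictions of $\be$ to $G_1$, $G_2$ and $K$ are strictly outer. The
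preceding proof gives continuous maps $c^i\colon G_i\to M$ satisfying
\eqref{eq:partial}, and we may take the same projection $f$ for both. Let $K$
act on $M_2(fMf)$ by $\Ad(c_k^1\oplus c_k^2)\circ\be_k$. The fixed point
algebra is isomorphic to a corner of the factor $M_2(M\rtimes_\be K)$. So the
two diagonal matrix units, which have the same trace, are equivalent in it.
This gives a unitary $w\in fMf$ with $c_k^1=wc_k^2\be_k(w^*)$ for $k\in K$.
We may therefore assume $c^1=c^2$ on $K$.

The pairs $(c,g)$ with $cc^*=f$ and $c^*c=\be_g(f)$ form a group under
$(c,g)(c',h)=(c\be_g(c'),gh)$. The homomorphisms $g\mapsto(c_g^i,g)$ extend to
a homomorphism $g\mapsto(c_g,g)$ on $G$. The map $c$ is continuous because $K$
is open, and Lemma \ref{lem:partial} applies.
\end{proof}

\end{document}
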